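\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\He}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\veps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Local smoothing on the Heisenberg group]{Local smoothing and Bochner--Riesz means on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
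We find the sharp local smoothing estimates, up to the endpoint and for all $2\le p<\infty$, for the wave equation of the sub-Laplacian on the three-dimensional Heisenberg group. This equation does not satisfy the cinematic curvature condition, and the loss of derivatives turns out to be $\max\{0,\frac23-\frac5{3p},1-\frac3p\}$. The same number is the critical index for the Bochner--Riesz means of the sub-Laplacian. In particular, the means of every positive order are bounded on $L^p$ precisely when $5/3\le p\le 5/2$. The proof represents a wave by a Markov chain of wave packets and analyzes the entropy of this chain.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with space-time $L^p$ estimates for a wave equation without cinematic curvature, and with the summability of the associated spectral expansions.

\subsection{Setting}

Let $\He=\mathbb C\times\R$ be the Heisenberg group, with $(z,u)(z',u')=(z+z',u+u'+\frac12\operatorname{Im}\bar zz')$. For $z=x+iy$ set
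\[
X:=\partial_x-\tfrac y2\partial_u,\qquad Y:=\partial_y+\tfrac x2\partial_u,\qquad U:=-i\partial_u,\qquad L:=-X^2-Y^2,
\]
and let $W^{\sigma,p}:=(1+L)^{-\sigma/2}L^p(\He)$. We study the equation
\begin{equation}\label{eq:wave}
(\partial_t^2+L)v=0,\qquad v(0)=f_0,\quad \partial_tv(0)=f_1 .
\end{equation}

On a compact Riemannian manifold of dimension $n$, a wave loses $(n-1)(\frac12-\frac1p)$ derivatives in $L^p$ at a fixed time, for $p\ge2$ \cite{SSS}. Sogge \cite{So} discovered that integration in time recovers part of this loss; see also \cite{MSS}. Decoupling gives the largest possible gain, of almost $1/p$ derivatives, for $p\ge 2(n+1)/(n-1)$ \cite{BD,BHS}. Liu, Rozendaal, Song and Yan \cite{LRSY} put these estimates in a form which is sharp for every $2<p<\infty$, by means of Hardy spaces for Fourier integral operators on manifolds with bounded geometry. The optimal range of $p$ on general compact manifolds is known for $n=2$ \cite{GWZ,GLMX} and for odd $n$ \cite{GHLW}, with further progress for even $n$ in \cite{W1}. A proof of the Euclidean conjecture has been announced in \cite{OAI} (see \cite{W2}).

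All these local smoothing results concern operators with cinematic curvature, and \eqref{eq:wave} lies outside that class for two reasons. Its light cones have a flat direction at every point, and near the characteristic set of $L$ the propagator is not a classical Fourier integral operator. M\"uller and Stein \cite{MS99} proved that the fixed-time loss is nevertheless $1-2/p$, as on $\R^3$, and M\"uller and Seeger \cite{MSe} reached the endpoint. We do not know of an earlier local smoothing estimate in $L^p([0,1]\times\He)$ for \eqref{eq:wave}.

\subsection{Local smoothing on the Heisenberg group}

Set
\[
\sigma(p):=\begin{cases}0&\text{if }2\le p\le\frac52,\\[2pt]
\frac23-\frac5{3p}&\text{if }\frac52\le p\le4,\\[2pt]
1-\frac3p&\text{if }4\le p\le\infty.\end{cases}
\]

\begin{theorem}\label{thm:main}
Let $p\in[2,\infty)$. If $\sigma>\sigma(p)$, then the solution to \eqref{eq:wave} satisfies
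\[
\Big(\int_0^1\|v(t)\|_{L^p(\He)}^p\ud t\Big)^{1/p}\le C\big(\|f_0\|_{W^{\sigma,p}}+\|f_1\|_{W^{\sigma-1,p}}\big).
\]
If $\sigma<\sigma(p)$, then no such inequality holds.
\end{theorem}

So almost $1/p$ derivatives are gained if and only if $p\ge4$, whereas the threshold on $\R^3$ is $p=3$. In the middle range $\sigma(p)=\frac13(5(\frac12-\frac1p)-\frac12)$. The number $5$ is neither the topological nor the homogeneous dimension of $\He$. It is the rate at which volume contracts along geodesics, found by Juillet \cite{Ju}.

\subsection{Bochner--Riesz means}

The means $(1-L)_+^\delta$ were studied by Mauceri \cite{Ma} and M\"uller \cite{Mu89}. Interpolation of the $L^1$ theory \cite{He,MS94,MS99} with $L^2$ shows that they are bounded on $L^p$ for $\delta>|1-2/p|$. The usual way to improve on this is closed, because there is no Stein--Tomas theorem on $\He$ \cite{Mu90}. On Heisenberg groups of higher dimension, M\"uller, Niedorf and Seeger \cite{MNS} have gone beyond interpolation using square functions for the wave equation. On $\He$ we obtain the critical index for every $p$.

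\begin{theorem}\label{thm:BR}
Let $p\in[2,\infty)$ and $\delta\ge0$. Then $(1-L)_+^\delta$ is bounded on $L^p(\He)$ and $L^{p'}(\He)$ if $\delta>\sigma(p)$, and it is unbounded on these spaces if $\delta<\sigma(p)$.
\end{theorem}

Lower bounds of Euclidean type for general sub-Laplacians are due to Martini, M\"uller and Nicolussi Golo \cite{MMN}. Theorem \ref{thm:BR} shows that the Euclidean index is not the correct one for $5/2<p<4$. A phenomenon of this kind was found for Hermite expansions by Lee and Ryu \cite{LR}. We do not address the endpoints $\sigma=\sigma(p)$ and $\delta=\sigma(p)$, nor Heisenberg groups of higher dimension.

\subsection{Random wave packets}

At each time scale we expand the wave in a frame of packets adapted to that scale. These frames are dilates of a single frame, built chart by chart like the spaces in \cite{LRSY}. The squared coefficients at successive scales are the marginals of a Markov chain which moves between overlapping packets. This follows from the max-flow min-cut theorem, as in Aaronson's hidden variable model \cite{Aa}. Our edge capacities differ from his and encode the uncertainty principle.

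The entropy of the chain is a Lipschitz submodular function of six scale parameters. Branching functions of this type were used by Keleti and Shmerkin \cite{KS} and, for point-line incidences, by Cohen, Pohoata and Zakharov \cite{CPZ}. The six phase space variables have pairwise non-proportional bidegrees, and this forces the entropy to have linear tangents along the relevant two-dimensional set of parameters. The arguments behind the projection theorems of Kaufman \cite{Ka} and Falconer \cite{Fa} constrain these tangents, and the constraints limit how fast a wave can focus.

This proves an estimate away from the characteristic set, in a norm related to the wave envelopes of \cite{GWZ} and the wave packet density of \cite{GHLW}. Near the characteristic set we combine the invariance of that norm under Fourier integral operators with planar local smoothing \cite{GWZ,GLMX}. Apart from standard analysis, the only other external input is the $L^\infty$ bound in \cite{MS99}.

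\subsection{Organization}

Section \ref{sec:phase} describes the phase space and the wave packets. In Section \ref{sec:chain} we construct the Markov chain and its entropy profile, which is analyzed in Section \ref{sec:profile}. The upper bounds in Theorems \ref{thm:main} and \ref{thm:BR} are proved in Section \ref{sec:LS}, and the lower bounds in Section \ref{sec:sharp}. Appendix \ref{sec:app} contains a planar incidence lemma.

\subsection{Notation and terminology}

The frequency is denoted by $\lambda$. We write $A\lessapprox B$ if $A\le C_\veps\lambda^\veps B$ for each $\veps>0$. A quantity is \emph{negligible} if it is $O(\lambda^{-N})$ for each $N$. Fix smooth cutoffs $0\le\beta,\zeta\le1$, equal to one on $[1/4,4]$ and $[-4,4]$ and supported in $[1/8,8]$ and $[-8,8]$ respectively, and set
\[
\Pi:=\beta(\sqrt L/\lambda)\,\zeta(U/\lambda).
\]
Smooth compactly supported functions of $L$, or of $(L,U)$, have Schwartz kernels \cite{Ve}. So $\Pi$ is uniformly bounded on each $L^p$, and $\|\Pi\|_{L^2\to L^\infty}\lesssim\lambda^2$. By finite speed of propagation, for $|t|\le1$ the kernel of $e^{-it\sqrt L}\Pi$ is negligible and rapidly decreasing outside a fixed compact set. Inequalities between vectors are meant coordinatewise.

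\section{Phase space and wave packets}\label{sec:phase}

Here we introduce a family of boxes in phase space, and wave packets which live on the smallest of them. We then define the norm in which the initial data will be measured.

\subsection{Relative positions}

Let $\cZ$ consist of all $Z=(t,g,\theta,\kappa)\in\R\times\He\times(\R/2\pi\Z)\times\R$. The \emph{momentum} $(\theta,\kappa)$ stands for the positive multiples of the covector at $g$ with values $\cos\theta,\sin\theta,\kappa$ on $X,Y,\partial_u$. The singularities of $e^{-it\sqrt L}f$ move along the \emph{rays}
\[
\dot g=\cos\theta\,X+\sin\theta\,Y,\qquad\dot\theta=\kappa,\qquad\dot\kappa=0 .
\]
For $Z,Z'\in\cZ$, let $(t',\tilde g,\tilde\theta,\kappa)$ be the point at time $t'$ on the ray through $Z$. Write $\tilde g^{-1}g'=(e^{i\tilde\theta}(x+iy),u)$ and set
\[
\Delta(Z,Z')=(T,k,\vartheta,y,u,\nu):=(t'-t,\ \kappa'-\kappa,\ \theta'-\tilde\theta,\ y,\ u,\ x+\kappa u).
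\]
The map $Z'\mapsto\Delta(Z,Z')$ preserves Lebesgue measure. We label the coordinates of $\R^6$ by $t,\kappa,\theta,y,u,\nu$, in this order, with basis vectors $e_t,\dots,e_\nu$. Define $\Delta*\Delta'$ by adding to $\Delta+\Delta'$ the following terms in the last four coordinates:
\begin{equation}\label{eq:law}
\begin{gathered}
kT',\qquad \vartheta T'+\tfrac12kT'^2,\qquad -yT'-\tfrac12\vartheta T'^2-\tfrac16kT'^3,\\
-ku'-(\vartheta+kT')y'-\tfrac12\textstyle\int_0^{T'}(\vartheta+k\tau)^2\ud\tau .
\end{gathered}
\end{equation}
This law is homogeneous for each of the weights
\[
a(s,w):=(s,\ w,\ s+w,\ 2s+w,\ 3s+w,\ 3s+2w).
\]

\begin{lemma}\label{lem:law}
Let $M\ge1$, $s\ge0$ and $s+w\ge0$. Set $\ell_i:=\lambda^{-a_i(s,w)}$ and $\eta:=\ell_t+\ell_\theta$. Suppose that $|\kappa|\le M(1+\ell_\kappa)$ at $Z$, and that $\Delta=\Delta(Z,Z')$ and $\Delta'=\Delta(Z',Z'')$ satisfy $|\Delta_i|,|\Delta_i'|\le M\ell_i$ for all $i$. Then, for an absolute constant $C$,
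\[
|\Delta_i(Z',Z)|\lesssim M^C\ell_i,\qquad|\Delta_i(Z,Z'')-(\Delta*\Delta')_i|\lesssim M^C\eta^2\ell_i .
\]
\end{lemma}

\begin{proof}
The relative position of two rays at equal times obeys $\dot k=0$, $\dot\vartheta=k$ and, with $z=x+iy$,
\begin{gather*}
\dot z=e^{i\vartheta}-1-i\kappa z,\qquad \dot u=\tfrac12(x\sin\vartheta-y\cos\vartheta-y),\\
\dot\nu=\cos\vartheta-1+\tfrac\kappa2(x\sin\vartheta+y-y\cos\vartheta).
\end{gather*}
At equal times, relative positions are inverted by $(z,u)\mapsto(-e^{-i\vartheta}z,-u)$ and composed by
\[
z''=z+e^{i\vartheta}z',\qquad u''=u+u'+\tfrac12\operatorname{Im}(\bar ze^{i\vartheta}z').
\]
Write $(\ell_i)=(r,\omega/r,\omega,\omega r,\omega r^2,\omega^2r)$ and suppress powers of $M$. Then $\kappa=O(\eta/r)$ and $x=\nu-\kappa u=O(\eta\omega r)$. For times $O(r)$, the equation for $z$ gives first $z=O(\omega r)$ and then $x=O(\eta\omega r)$. Hence $\dot y=\vartheta$, $\dot u=-y$ and $\dot\nu=-\vartheta^2/2$, up to errors $O(\eta^2\ell_i/r)$. Similarly $y''=y+y'$, $u''=u+u'$ and $\nu''=\nu+\nu'-ku'-\vartheta y'$, up to errors $O(\eta^2\ell_i)$. To get the second estimate, let $\Delta$ evolve for time $T'$ and compose with $\Delta'$. To get the first, let it evolve for time $-T$ and invert.
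\end{proof}

\subsection{Boxes}

The quadratic terms in \eqref{eq:law} correspond to five \emph{triples} $(i,j,k)$:
\begin{equation}\label{eq:triples}
(t,\kappa,\theta),\quad(t,\theta,y),\quad(t,y,u),\quad(y,\theta,\nu),\quad(u,\kappa,\nu),
\end{equation}
meaning that $\pm\Delta_j\Delta_i'$ occurs in coordinate $k$. For $a\in\R^6$, the \emph{slack} of a triple is $a_i+a_j-a_k$. Let $\cC$ be the cone on which all slacks are non-negative. They all vanish at $a(s,w)$. Set
\[
B_a^M(Z):=\{Z'\in\cZ:|\Delta_i(Z,Z')|\le M\lambda^{-a_i}\text{ for all }i\}.
\]
For $a=a(s,w)$ these are two-parameter balls as in \cite{TW}. On $B_a^1$, a monomial of \eqref{eq:law} in coordinate $k$ is $O(\lambda^{-a_k-\Sigma})$, where $\Sigma$ is a sum of slacks. For monomials of degree at least three, two or more different triples occur in $\Sigma$.

For a small absolute constant $c_0>0$, let
\[
\cA:=\{a\in\cC:|a-a(s,w)|\le c_0\min(s,s+w)\text{ for some }(s,w)\in\R^2\}.
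\]
For $a\in\cA$, the factor $\eta^2$ in Lemma \ref{lem:law} compensates for the difference between $a$ and $a(s,w)$. So, if $|\kappa|\le M(1+\lambda^{-a_\kappa})$ and $Z'\in B_a^M(Z)$, then
\begin{equation}\label{eq:quasi}
B_a^M(Z')\subseteq B_a^{M'}(Z)\quad\text{and}\quad Z\in B_a^{M'}(Z'),\quad\text{with }M'\lesssim M^C .
\end{equation}
For the second assertion one takes $Z''=Z$ and solves for $\Delta'$, one coordinate at a time.

Let $\cZ_0:=\{|\kappa|\le2C_0\}$, for a large constant $C_0$. For $a\in\cA$, a maximal disjoint family of boxes $B_a^1(Z)$, $Z\in\cZ_0$, yields a partition $\cP_a$ of $\cZ_0$ into \emph{cells}. Each cell lies in $B_a^{O(1)}(Z)$ for any of its points $Z$. By comparing volumes, $B_a^M(Z)$ meets $O(M^C)$ cells, and for $a\le b$ a cell of $\cP_a$ meets $O(\lambda^{\sum_i(b_i-a_i)})$ cells of $\cP_b$.

\subsection{Wave packets}

Fix $s_*\in(0,1)$. Let $0\le s\le s_*$ and $r\eqsim\lambda^{-s}$. The uncertainty principle at time scale $r$ corresponds to
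\[
a^\circ(s):=a\big(s,\tfrac{1-3s}2\big)=\big(s,\tfrac{1-3s}2,\tfrac{1-s}2,\tfrac{1+s}2,\tfrac{1+3s}2,1\big).
\]
A \emph{packet of scale $r$} with center $Z$ is, up to a negligible Schwartz function, a function on $\He$ of the form
\begin{equation}\label{eq:packet}
(\lambda/r)\,\varphi\big(\lambda\nu,\ (\lambda/r)^{1/2}y,\ (\lambda/r^3)^{1/2}u\big).
\end{equation}
Here $\nu,y,u$ are the affine coordinates given by $\Delta(Z,\cdot)$ at the time of $Z$. The function $\varphi$ ranges over a bounded subset of $\mathcal S(\R^3)$, and $\hat\varphi$ is supported where its first variable is positive and comparable to one.

Let $\Gamma:=\Z[i]\times\frac12\Z\subseteq\He$, and choose a real $\chi\in C_c^\infty(\He)$ whose translates $\chi_\gamma:=\chi(\gamma^{-1}\cdot)$ satisfy $\sum_{\gamma\in\Gamma}\chi_\gamma^2=1$. Multiply the dyadic-parabolic Parseval frame of $L^2(\R^3)$ from \cite{Sm} by $\chi$, and take all left translates by $\Gamma$. The result is a Parseval frame $\cF_1$ of $L^2(\He)$. Let $\cF_r$ be its image under the unitary dilation $\phi\mapsto r^{-2}\phi(z/r,u/r^2)$. Each element has a center, given by its position and codirection, to which we may attach any time.

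An element of $\cF_r$ is \emph{regular} if its center satisfies $|\kappa|\le C_0(1+(\lambda r^3)^{-1/2})$, and the underlying Euclidean frame element has frequency in $[\lambda r/C_0,C_0\lambda r]$ and position within distance one of $\operatorname{supp}\chi$. Regular elements are packets of scale $r$, and a box $B^M_{a^\circ(s)}$ contains $O(M^C)$ of their centers at a given time.

\begin{lemma}\label{lem:packet}
The following statements hold.
\begin{enumerate}
\item The coefficients of $\Pi f$ along the irregular elements of $\cF_r$ have negligible $\ell^2$ norm, relative to $\|f\|_2$.
\item For $|t|\le r$, the operator $e^{-it\sqrt L}$ maps a regular element of $\cF_r$ to a packet of scale $r$, the center being moved along its ray. For $r=1$ the same holds for $e^{-im(\sqrt L,U)}$ and the associated contact transformation, if $m(\tau,\mu)$ is real, smooth and homogeneous of degree one for $\tau>0$.
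\item Let $\phi,\phi'$ be such packets, of scales $\lambda^{-s},\lambda^{-s'}$ and with simultaneous centers $Z,Z'$. Let $M=\lambda^\veps$ with $\veps>0$. Then $\langle\phi,\phi'\rangle$ is negligible unless $B^M_{a^\circ(s)}(Z)$ and $B^M_{a^\circ(s')}(Z')$ intersect.
\end{enumerate}
\end{lemma}

\begin{proof}
Dilate so that $r$ becomes $1$, and set $\hbar:=(\lambda r)^{-1}\lesssim\lambda^{s_*-1}$. A smooth compactly supported function of $(\hbar^2L,\hbar U)$ is also such a function of the commuting pair $\hbar^2(L+U^2)$, $\hbar U$, whose first member is elliptic. It is therefore a left-invariant semiclassical pseudodifferential operator, with the expected symbol and microsupport \cite[Chapter 8]{DS}. By finite speed of propagation, this can be checked on a compact quotient of $\He$. Together with the exact localization $|U|\le8\lambda r^2$, it gives (1).

On a regular element, the propagators in (2) agree up to negligible errors with $e^{-iP/\hbar}$, where $P$ is an operator of this kind whose principal symbol is homogeneous in the relevant region. They thus act as products of boundedly many Fourier integral operators $\int e^{i\Phi(g,\xi)}b(g,\xi)\hat\phi(\xi)\ud\xi$ of order zero. On a dyadic-parabolic region, $\Phi$ can be linearized in $\xi$ and the remainder absorbed in $b$. This is the standard fact that such operators map packets to packets \cite{Sm,CD}.

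In (3), the inner product is negligible unless the spatial boxes in \eqref{eq:packet} share a point $g$ and the dual Euclidean frequency boxes share a covector, after a dilation by $\lambda^{\veps/2}$. Evaluating this covector on $X,Y,\partial_u$ at $g$ gives a momentum. When $\phi$ is dilated to scale one, this momentum is within $O(\lambda^{\veps/2}\hbar^{1/2})$ of that of $Z$, and likewise for $\phi'$. Together with $g$, it defines a point of both boxes.
\end{proof}

\subsection{An invariant norm}

Let $\omega=\lambda^{-w}\in[\lambda^{-1/2},1]$ be dyadic. Sort the regular elements of $\cF_1$ in the chart at the identity into groups, according to the cell of $\cP_{a(0,w)}$ which contains their center at time zero. Let $\mathcal G_\omega$ consist of these groups and their translates by $\Gamma$. For $2\le p<\infty$ set
\[
\|f\|_{p,\lambda}^p:=\sum_\omega\sum_{G\in\mathcal G_\omega}\omega^4\Big(\omega^{-4}\sum_{\phi\in G}|\langle f,\phi\rangle|^2\Big)^{p/2}.
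\]
The term with $\omega\eqsim\lambda^{-1/2}$ corresponds to the $\mathcal H^{1/p-1/2,p}_{FIO}$ norm of \cite{HPR,LRSY}, for a left-invariant Riemannian metric on $\He$.

\begin{lemma}\label{lem:norm}
Let $\lambda$ be large, $f=\Pi f$, and $m$ as in Lemma \ref{lem:packet}. Then
\begin{gather*}
\lambda^{-2}\|f\|_p\lesssim\|f\|_{p,\lambda}\lessapprox\|f\|_p,\\
\|e^{-im(\sqrt L,U)}f\|_{p,\lambda}\lessapprox\|f\|_{p,\lambda},\qquad\sum_{\gamma\in\Gamma}\|\Pi(\chi_\gamma^2f)\|_{p,\lambda}^p\lessapprox\|f\|_{p,\lambda}^p .
\end{gather*}
\end{lemma}

\begin{proof}
The packets in $G\in\mathcal G_\omega$ are concentrated on a set of measure $\lessapprox\omega^4$, so $\sum_{\phi\in G}|\langle f,\phi\rangle|^2\lessapprox\omega^4\|f\|_\infty^2$. Interpolation with Bessel's inequality gives the upper bound in the first line. The lower bound follows from the term $\omega=1$, Bernstein's inequality and Lemma \ref{lem:packet} (1). Here and below the negligible errors decay rapidly in the distance between charts. They are therefore $O(\lambda^{-N})\|f\|_p$, and can be absorbed.

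At a fixed time the boxes $B_{a(0,w)}$ are the balls of the contact structure, so a contact transformation distorts them by a bounded factor. By Lemma \ref{lem:packet}, the matrix of $e^{-im(\sqrt L,U)}$ then couples each group in $\mathcal G_\omega$ to $\lessapprox1$ others. This matrix is a contraction on $\ell^2$, which proves the invariance. The same argument applies to the pseudodifferential operators $\Pi\chi_\gamma^2$, whose matrices are moreover negligible away from $\gamma$.
\end{proof}

\section{From waves to entropy profiles}\label{sec:chain}

In this section we replace a wave by a random point of $\cZ_0$, and we record what the wave equation says about the entropy of that point.

Throughout, $2<p<\infty$, $q:=p/2$, and $\lambda$ tends to infinity along a sequence. For each $\lambda$ we are given $f=\Pi\tilde f$, where $\operatorname{supp}\tilde f\subseteq\operatorname{supp}\chi$, $\|f\|_2=1$ and $\|\tilde f\|_2\le\lambda^{O(1)}$. We write $f(t):=e^{-it\sqrt L}f$.

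\subsection{A coupling lemma}

\begin{lemma}\label{lem:flow}
Let $K=(K_{ji})$ be a contraction between two finite orthogonal sums of Hilbert spaces. Let $c'=Kc$, and suppose that $\|c'\|=\|c\|$. Then there are $\mathfrak m_{ij}\ge0$ such that
\[
\sum_j\mathfrak m_{ij}=\|c_i\|^2,\qquad\sum_i\mathfrak m_{ij}=\|c_j'\|^2,\qquad\mathfrak m_{ij}\le2\|K_{ji}\|\,\|c_i\|\,\|c_j'\| .
\]
\end{lemma}

\begin{proof}
For sets of indices $I,J$, split $c=c_I+c_{I^c}$ in $\|c_J'\|^2=\langle Kc,c_J'\rangle$. Since $2|\langle Kc_I,c_J'\rangle|\le\|c_I\|^2+\|c_J'\|^2$, we get
\[
\|c_J'\|^2\le\|c_I\|^2+\sum_{i\notin I,\,j\in J}2\|K_{ji}\|\,\|c_i\|\,\|c_j'\| .
\]
Join a source to each $i$, each $i$ to each $j$, and each $j$ to a sink, with capacities $\|c_i\|^2$, $2\|K_{ji}\|\|c_i\|\|c_j'\|$ and $\|c_j'\|^2$. The inequality says that every cut has capacity at least $\|c\|^2$. A maximal flow therefore saturates the edges at the source and at the sink.
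\end{proof}

\subsection{The Markov chain}

Let $n$ be a power of two. For $0\le j\le n$ let $s_j:=js_*/n$, choose a dyadic $r_j\in(\frac12\lambda^{-s_j},\lambda^{-s_j}]$, and set
\[
N_j:=\max(1,(\lambda r_j^3)^{-1/2})\eqsim\lambda^{(a_u^\circ(s_j)-1)_+},\qquad V_j:=N_jr_j^2\lambda^{-2}.
\]
Let $\tau_v$ denote translation by $(0,v)\in\He$. We say that $Z'$ is \emph{near} $Z$ at level $j$ if $Z'\in B^M_{a^\circ(s_j)}(\tau_vZ)$ for some $|v|\le M/\lambda$, where $M=\lambda^{o(1)}$. Since $\tau_v$ preserves $\Delta$, this relation is symmetric and transitive by \eqref{eq:quasi}.

If $N_j>1$, then the packets of scale $r_j$ are thinner in $u$ than the wavelength $1/\lambda$, and we combine them into \emph{blocks}. Consider the regular elements of $\cF_{r_j}$ centered over a fixed large compact subset of $\He$. Choose a maximal set of their centers for which the sets $\bigcup_{|v|\le1/\lambda}B^1_{a^\circ(s_j)}(\tau_vZ)$ are disjoint, and assign each element to a chosen center whose set meets its own. If $N_j=1$, let each of these elements be a block by itself. In both cases a block has $O(N_j)$ elements, and a point is near the centers of $\lambda^{o(1)}$ blocks. All other elements of $\cF_{r_j}$ form one exceptional block.

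A \emph{state} $S$ of level $j$ consists of a dyadic interval $I=[t_I,t_I+r_j)\subseteq[0,1)$ and a block. Its center $Z_S$ is the center of the block, placed at time $t_I$, and its \emph{intensity} is
\[
\rho(S):=V_j^{-1}\sum_{\phi\text{ in the block}}|\langle f(t_I),\phi\rangle|^2 .
\]

\begin{lemma}\label{lem:chain}
There is a Markov chain $S_0,\dots,S_n$ of states, with intervals $I_0\supseteq\dots\supseteq I_n$ and law $\PP$, such that:
\begin{enumerate}
\item $\PP(S_j=S)=r_jV_j\rho(S)$, and given $S_0,\dots,S_j$ the interval $I_{j+1}$ is uniformly distributed in $I_j$;
\item $\PP(S_j=S\mid S_{j+1}=S')\lesssim(\rho(S)/\rho(S'))^{1/2}$ if $S$ and $S'$ are not exceptional;
\item outside an event of negligible probability, no $S_j$ is exceptional, and the chain determines a point $Z^*\in\cZ_0$ which is near $Z_{S_j}$ at level $j$ for every $j$;
\item $\int_0^1\|f(t)\|_p^p\ud t\lessapprox\lambda^{p(1-s_*)}\,\mathbb E\,\rho(S_n)^{q-1}$.
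\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_j$ be the analysis operator of $\cF_{r_j}$. For $I'\subseteq I$ of levels $j+1$ and $j$, the contraction
\[
K:=W_{j+1}\,\zeta(U/2\lambda)\,e^{-i(t_{I'}-t_I)\sqrt L}\,W_j^*
\]
maps $W_jf(t_I)$ to $W_{j+1}f(t_{I'})$. From a state with interval $I$, we choose $I'$ uniformly and then choose a block using the coupling in Lemma \ref{lem:flow}. This gives (1).

By \eqref{eq:packet}, a packet $\phi$ of scale $r_j$ satisfies
\begin{equation}\label{eq:sup}
\|\phi\|_1\lesssim r_j/\lambda,\qquad\|\zeta(U/2\lambda)\phi\|_\infty\lesssim N_j^{-1}\lambda/r_j .
\end{equation}
So the entries of $K$ between regular elements are $O(N_j^{-1}r_{j+1}/r_j)$. The part of $K$ between two non-exceptional blocks thus has Hilbert--Schmidt norm $O((V_{j+1}/V_j)^{1/2})$, and (2) follows from the upper bound in Lemma \ref{lem:flow}.

The exceptional blocks carry negligible mass, and there are only polynomially many blocks. By Lemmas \ref{lem:packet} and \ref{lem:flow} we may therefore assume that, for each $j<n$, some point $Z_j'$ is near $Z_{S_j}$ at level $j$ and near $Z_{S_{j+1}}$ at level $j+1$. This remains true after moving $Z_j'$ along its ray to time $t_{I_n}$. Let $Z^0\in\cZ_0$ be the point at that time on the ray through $Z_{S_0}$.

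Suppose that $Z^j$ is near $Z_{S_i}$ at level $i$ for all $i\le j$. After a central translation of $Z_j'$ by at most $\lambda^{o(1)-1}$, we have $Z_j'\in B^M_{a^\circ(s_j)}(Z^j)$. Let $Z^{j+1}$ have the position of $Z_j'$ and the momentum of $Z^j$. Only the coordinates $y,u,\nu$ of $\Delta(Z^j,Z^{j+1})$ are nonzero, and these coordinates of $a^\circ(s)$ are non-decreasing in $s$. Hence $Z^{j+1}$ is near $Z^j$ at all levels $i\le j$. Only the coordinates $\kappa,\theta$ of $\Delta(Z_j',Z^{j+1})$ are nonzero, and these coordinates of $a^\circ(s)$ decrease. Hence $Z^{j+1}$ is near $Z_j'$ at level $j+1$. By induction, $Z^*:=Z^n$ satisfies (3).

For (4), let $t\in I$ with $|I|=r_n$. Expand $f(t_I)$ in $\cF_{r_n}$ and apply $\zeta(U/2\lambda)e^{-i(t-t_I)\sqrt L}$. By \eqref{eq:sup}, the block of a state $S$ contributes a function of size $O(\rho(S)^{1/2})$, concentrated on a set of measure $\lessapprox V_n$. These sets have overlap $\lessapprox\lambda r_n$, since there are at most that many momenta at level $n$. The exceptional block is negligible in $L^2$, and so also in $L^p$ once we apply a slightly larger version of $\Pi$ to the whole sum. This error can be absorbed because $\|f(t)\|_p\gtrsim1$. Finally, $\sum_Sr_nV_n\rho(S)^q=\mathbb E\,\rho(S_n)^{q-1}$.
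\end{proof}

For fixed $n$, the tolerance $M$ in (3) can be any positive power of $\lambda$. We now let $n\to\infty$ so slowly with $\lambda$ that the lemma still holds with $(CM^C)^n=\lambda^{o(1)}$ for each $C$.

\subsection{The profile}

By pigeonholing, there is a dyadic number $\rho_*$ for which the event $E:=\{\rho_*\le\rho(S_n)<2\rho_*\}$ satisfies
\begin{equation}\label{eq:level}
\mathbb E\,\rho(S_n)^{q-1}\lessapprox\rho_*^{q-1}\PP(E),\qquad\rho_*,\PP(E)=\lambda^{O(1)} .
\end{equation}
Let $\QQ:=\PP(\,\cdot\mid E)$, and set $Z:=\tau_vZ^*$, where $v$ is uniform in $[0,1/\lambda]$ and independent of the chain. On the negligible event where $Z^*$ is undefined, we let it be a fixed point of $\cZ_0$.

For a discrete random variable $\xi$, let $\QQ(\xi)$ be the probability of the value that $\xi$ takes. Set $\sH(\xi):=-\log_\lambda\QQ(\xi)$ and $\sH(\xi\mid\xi'):=\sH(\xi,\xi')-\sH(\xi')$. These are random variables. We write $\preceq$ and $\simeq$ for relations which hold up to a term that tends to zero in $\QQ$-probability. Markov's inequality gives two rules.
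\begin{enumerate}
\item[(E1)] If, outside an event of probability $o(1)$, each value of $\xi$ leaves at most $\lambda^{c+o(1)}$ values for $\xi'$, then $\sH(\xi')\le\sH(\xi,\xi')\preceq\sH(\xi)+c$. When $c=0$ we say that $\xi$ \emph{determines} $\xi'$.
\item[(E2)] $\sH(\xi\mid\xi',\xi'')\preceq\sH(\xi\mid\xi')$.
\end{enumerate}
Indeed, $1/\QQ(\xi'\mid\xi)$ has expectation at most $\lambda^{c+o(1)}$ off the excluded event, and $\QQ(\xi\mid\xi')/\QQ(\xi\mid\xi',\xi'')$ has expectation at most one. We also write $\cP_a$ for the cell which contains $Z$, and $\sH_a:=\sH(\cP_a)$.

\begin{definition}\label{def:profile}
A function $H:\cA\to\R$ is a \emph{profile} of $Z$ if, along a subsequence,
\[
\liminf_{\lambda\to\infty}\QQ\big(|\sH_a-H(a)|\le\veps\text{ for all }a\in\cA'\big)>0
\]
for each finite $\cA'\subseteq\cA$ and each $\veps>0$. Its \emph{density} is
\[
F(s,w):=a_t+a_y+a_u+a_\nu-H(a),\qquad a=a(s,w),
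\]
and $F^\circ(s):=F(s,\frac{1-3s}2)$.
\end{definition}

\begin{proposition}\label{prop:profile}
There are a Lipschitz profile $H$ and a non-decreasing function $\Theta:[0,s_*]\to\R$ with the following properties, whenever $h\ge0$ and all arguments of $H$ lie in $\cA$.
\begin{enumerate}
\item[(H1)] If $a\le b$, then $0\le H(b)-H(a)\le\sum_i(b_i-a_i)$.
\item[(H2)] If $a\le b$ and $a_i=b_i$, then $H(b+he_i)-H(b)\le H(a+he_i)-H(a)$.
\item[(H3)] If $a_\kappa+h\le0$, then $H(a+he_\kappa)=H(a)$. If $a_\nu\le1\le a_u$, then $H(a+he_u)=H(a)+h$.
\item[(H4)] If $0<s<s'=s+h<s_*$ are continuity points of $\Theta$ and $h$ is small, then
\[
H(a^\circ(s)+he_t)-H(a^\circ(s))\ge h-\Theta(s')+\Theta(s).
\]
\item[(H5)] For the same $s,s'$ and for $b=a^\circ(s')$,
\[
F^\circ(s')-F^\circ(s)\le\Theta(s')-\Theta(s)+2\big(H(b+\tfrac{3h}2e_\kappa+\tfrac h2e_\theta)-H(b)\big).
\]
\end{enumerate}
Moreover, along the subsequence and for each $w\in[0,1/2]$,
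\begin{align}
\int_0^1\|f(t)\|_p^p\ud t&\le\lambda^{(q-1)F^\circ(s_*)-q\Theta(s_*)+p(1-s_*)+o(1)},\label{eq:top}\\
\|f\|_{p,\lambda}^p&\ge\lambda^{(q-1)F(0,w)-q\Theta(0)-o(1)}.\label{eq:bottom}
\end{align}
\end{proposition}

The function $\Theta$ measures how unlikely the event $E$ is, scale by scale. Property (H4) comes from conservation of energy, and (H5) from the uncertainty principle.

\begin{proof}
Set $\Theta_j:=\log_\lambda(\QQ(S_j)/\PP(S_j))$. By the Markov property, $\lambda^{\Theta_j}$ is the density of $\QQ$ with respect to $\PP$ on the $\sigma$-algebra generated by $S_0,\dots,S_j$. Markov's inequality then yields
\begin{equation}\label{eq:mart}
\log_\lambda(\QQ(\xi)/\PP(\xi))\preceq\Theta_j\quad\text{for each function $\xi$ of }S_0,\dots,S_j .
\end{equation}
In particular $0\preceq\Theta_j\preceq\Theta_{j'}\preceq\Theta_n=-\log_\lambda\PP(E)$ for $j\le j'$.

Consider the variables $\sH_a$, for $a$ in a countable dense subset of $\cA$, and $\Theta_j$, for $s_j/s_*$ a given dyadic rational. Each of them is bounded in probability, so their joint law converges along a subsequence. Let $(H,\Theta)$ be a point in the support of the limit. By (E1) we have $|\sH_a-\sH_b|\preceq C|a-b|$, so $H$ extends to a Lipschitz profile on $\cA$. Every relation $\preceq$ between finitely many of the $\sH_a$ and $\Theta_j$ passes to $(H,\Theta)$. We extend $\Theta$ monotonically to $[0,s_*]$.

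Rule (E1) gives (H1), and also the first part of (H3) because $|\kappa|\le2C_0$. In (H2), the cell $\cP_b$ determines $\cP_a$, and the pair $(\cP_b,\cP_{a+he_i})$ determines $\cP_{b+he_i}$. So (H2) follows from (E2).

If $a_\nu\le1$, then the definition of $Z$ shows that
\begin{equation}\label{eq:noise}
\sH(\cP_a\mid S_0,\dots,S_n)\simeq(a_u-1)_+ .
\end{equation}
With (E2), this gives $\sH(\cP_{a+he_u}\mid\cP_a)\succeq h$ for $a_u\ge1$, which completes (H3). It also gives
\begin{equation}\label{eq:lower}
\sH_a\succeq\sH(\xi)+(a_u-1)_+
\end{equation}
whenever $\xi$ is a function of the chain that is determined by $\cP_a$. By Lemma \ref{lem:chain} (3), this applies to $a=a^\circ(s_j)$ and $\xi=S_j$, and in that case (E1) gives the reverse inequality. Using Lemma \ref{lem:chain} (1), we obtain
\begin{equation}\label{eq:rho}
\sH_a\simeq\sH(S_j)+(a_u-1)_+,\qquad\log_\lambda\rho(S_j)\simeq a_t+a_y+a_u+a_\nu-\sH_a-\Theta_j
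\end{equation}
for $a=a^\circ(s_j)$. Taking $j=n$, we deduce \eqref{eq:top} from \eqref{eq:level} and Lemma \ref{lem:chain} (4).

By continuity, it suffices to prove (H4) and (H5) for $s=s_j$ and $s'=s_{j'}$. Apply \eqref{eq:mart}, at level $j'$, to $\xi=(S_j,I_{j'})$. Since $\PP(\xi)=\PP(S_j)r_{j'}/r_j$, we get $\sH(\xi)-\sH(S_j)\succeq h-\Theta_{j'}+\Theta_j$. Now $\xi$ is determined by $\cP_{a^\circ(s)+he_t}$, so \eqref{eq:lower} and \eqref{eq:rho} give (H4).

Conditioning on $E$ does not change the backward transition probabilities. By Lemma \ref{lem:chain} (2),
\[
\sH(S_j,\dots,S_{j'})-\sH(S_{j'})\succeq\tfrac12\log_\lambda\big(\rho(S_{j'})/\rho(S_j)\big).
\]
The vector $b+\frac{3h}2e_\kappa+\frac h2e_\theta$ dominates $a^\circ(s_i)$ for all $j\le i\le j'$. Its cell therefore determines $(S_j,\dots,S_{j'})$, and (H5) follows from \eqref{eq:lower} and \eqref{eq:rho}.

Finally, let $\omega\eqsim\lambda^{-w}$ and let $\xi$ be the group in $\mathcal G_\omega$ containing the element of $S_0$. Then $\sH(\xi)\simeq\sH_{a(0,w)}$. Let $\veps>0$. By \eqref{eq:mart}, the two inequalities
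\[
\omega^{-4}\PP(\xi)\ge\lambda^{F(0,w)-\Theta(0)-\veps},\qquad\Theta_0\le\Theta(0)+\veps
\]
hold together with $\QQ$-probability $\gtrsim1$. They only involve $S_0$, so they hold with $\PP$-probability $\gtrsim\lambda^{-\Theta(0)-\veps}$. Since $\|f\|_{p,\lambda}^p\ge\mathbb E(\omega^{-4}\PP(\xi))^{q-1}$, this proves \eqref{eq:bottom}.
\end{proof}

\section{Analysis of profiles}\label{sec:profile}

In this section $H$ and $\Theta$ are as in Proposition \ref{prop:profile}. We show that $H$ has linear tangents at almost every point $a(s,w)$, we derive relations between their slopes, and we use these to bound the growth of $F$.

\subsection{Linear tangents}

Rademacher's theorem does not suffice here, because the points $a(s,w)$ form a null set in $\R^6$. Order the coordinates by the ratio of the coefficients of $w$ and $s$ in $a(s,w)$:
\begin{equation}\label{eq:order}
t,\ u,\ y,\ \nu,\ \theta,\ \kappa .
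\end{equation}
For a set $J$ of at least two coordinates, let $\Sigma_J\subseteq\R^J$ be the projection of the plane $\{a(s,w)\}$. Let $\cC_J\subseteq\R^J$ be the cone defined by those triples that are contained in $J$.

\begin{lemma}\label{lem:split}
Let $G$ be a Lipschitz function satisfying (H2), defined on the part of $\cC_J$ near an open subset $O$ of $\Sigma_J$. Let $i$ be the first or last element of $J$ in \eqref{eq:order}. Then for almost every $a\in O$ there is an $\alpha_i(a)\in\R$ such that
\begin{equation}\label{eq:strict}
G(a+v+he_i)-G(a+v)=\alpha_i(a)h+o(|v|+h)\qquad(v\in\cC_J,\ h>0).
\end{equation}
On almost every segment in $O$ with $a_i$ constant, $\alpha_i$ is non-increasing in the direction in which the other coordinates increase.
\end{lemma}

\begin{proof}
By the choice of $i$ we have $e_i\in\cC_J$, and there is a $d\in\Sigma_J$ with $d_i=0$ and $d_j>0$ for all $j\ne i$. For $c$ in a countable dense subset of $O$, the function $G_c(\xi):=G(c+(\xi-c_i)e_i)$ is Lipschitz on an interval to the right of $c_i$. Fix $\xi$ outside the null set where one of these functions fails to be differentiable.

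For $a\in O$ with $a_i=\xi$, let $\alpha^+(a)$ be the infimum of the slopes for which ``$\le$'' holds in \eqref{eq:strict}, and let $\alpha^-(a)\le\alpha^+(a)$ be the supremum of those for which ``$\ge$'' holds. Let $a'=a+\tau d$ with $\tau>0$ lie on the same segment. Choose $c$ close to $(a+a')/2$, with $c_i<\xi$ and $a_j<c_j<a_j'$ for $j\ne i$. Two applications of (H2) give $\alpha^+(a')\le G_c'(\xi)\le\alpha^-(a)$. So the intervals $[\alpha^-,\alpha^+]$ are ordered along the segment, and all but countably many of them are points.
\end{proof}

Let $s>0$ and $s+w>0$. We call $\alpha\in\R^6$ a \emph{tangent} at $P=(s,w)$ if there are $P_l\to P$ and $h_l\downarrow0$ such that
\begin{equation}\label{eq:tangent}
h_l^{-1}\big(H(a(P_l)+h_lv)-H(a(P_l))\big)\to\alpha\cdot v
\end{equation}
locally uniformly for $v\in\cC$. By (H1), every tangent lies in $[0,1]^6$.

\begin{lemma}\label{lem:tangent}
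At almost every $P$ there is a tangent $\alpha$ with the following properties.
\begin{enumerate}
\item The function $H\circ a$ is differentiable at $P$, with differential $\alpha\cdot a(\cdot)$.
\item The slopes $\alpha_t$ and $\alpha_\kappa$ are those in \eqref{eq:strict}. In particular, $\alpha_\kappa$ is non-increasing in $s$ on almost every line $w=\mathrm{const}$.
\item In an open set where $\alpha_\kappa=0$ almost everywhere, \eqref{eq:strict} also holds for $\alpha_\theta$, and $\alpha_\theta$ is non-increasing in $s$ on almost every segment $s+w=\mathrm{const}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be a point where $H\circ a$ is differentiable and \eqref{eq:strict} holds for $t$ and $\kappa$. By the Arzel\`a--Ascoli theorem, some blow-up of $H$ at $a(P)$ converges. The limit has the form $\alpha_tv_t+\alpha_\kappa v_\kappa+G(v_J)$ with $J=\{u,y,\nu,\theta\}$, where $G$ satisfies (H2) on $\cC_J$ and is linear on $\Sigma_J$. Apply Lemma \ref{lem:split} to $G$, for $u$ and $\theta$, and blow up again at a point of $\Sigma_J$. The new limit is the sum of a linear function and a function of $(v_y,v_\nu)$, and it is still linear on the plane. As the plane projects onto these two coordinates, the limit is linear. A diagonal argument shows that it is a tangent.

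In (3), let $b\in\cC$ be close to $a(P)$. For almost every value of $b_\kappa$ there is a point $P'=(s',b_\kappa)$ of the open set with $a(P')\le b$ and $\alpha_\kappa(P')=0$. By (H1) and (H2), $H$ is then independent of the $\kappa$ coordinate near $a(P)$. Lemma \ref{lem:split} now applies with $J=\{t,u,y,\nu,\theta\}$ and $i=\theta$, and the resulting slope persists under both blow-ups.
\end{proof}

\subsection{Relations between the slopes}

\begin{proposition}\label{prop:slopes}
Let $\alpha$ be a tangent and $(i,j,k)$ a triple in \eqref{eq:triples}. Then
\[
\alpha_i>0\Rightarrow\alpha_k\ge\alpha_j,\qquad\alpha_j>0\Rightarrow\alpha_k\ge\alpha_i,\qquad\alpha_i+\alpha_j>1\Rightarrow\alpha_k=1 .
\]
\end{proposition}

\begin{proof}
The only linear relation between the five slacks is that the first and fourth have the same sum as the third and fifth. So there is a $v\in\cC$ for which the given triple has slack zero and the others have slack at least two. With $P_l,h_l$ as in \eqref{eq:tangent} and $l$ large, set $b:=a(P_l)+h_lv$ and $\delta:=\lambda^{-h_l}$. For $d\in[0,1]^3$ with $d_3\le d_1+d_2$, the vector $b(d):=b+h_l(d_1e_i+d_2e_j+d_3e_k)$ lies in $\cA$.

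Let $Q$ be a cell of $\cP_b$ and $Z_Q\in Q$. Measure each coordinate $\Delta_m$ in the unit $\lambda^{-b_m}$, and let $A,B,C$ be the coordinates $i,j,k$ of $\Delta(Z_Q,\cdot)$. They are bounded on $Q$. In these units, every monomial in \eqref{eq:law} except that of the given triple is $O(\delta)$. So are the errors in Lemma \ref{lem:law}, once $h_l$ is small in terms of $P$. Hence, after changing the sign of coordinate $k$ if necessary, the coordinates $i,j,k$ of the relative position of two points of $Q$ are
\[
A'-A,\qquad B'-B,\qquad C'-C-B(A'-A),
\]
up to $O(\delta)$. Within $Q$, the cells of $\cP_{b(d)}$ and the preimages of the $d$-boxes of Appendix \ref{sec:app} therefore cover each other boundedly.

Let $\veps>0$. By \eqref{eq:tangent}, (E1) and Definition \ref{def:profile}, for a fixed large $l$ there is an event $E'$ of probability $\gtrsim1$ on which
\[
\QQ(\cP_{b(d)}\mid\cP_b)=\delta^{\alpha_id_1+\alpha_jd_2+\alpha_kd_3+O(\veps)}
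\]
for all $d$ in a finite $\veps$-net. Choose $Q$ with $\QQ(E'\mid Q)\gtrsim1$. Conditionally on $E'\cap Q$, the random point $(A,B,C)$ satisfies the hypothesis of Lemma \ref{lem:planar}, with $O(\veps)$ in place of $\veps$. That lemma gives the three implications.
\end{proof}

\subsection{Growth of the density}

Let
\[
\mathcal T:=\{(s,w):0\le s\le s_*,\ s+w\ge0,\ 3s+2w\le1\}.
\]
We call the side $3s+2w=1$ the \emph{uncertainty line}. The next result is where the exponents $5/2$ and $4$ originate.

\begin{proposition}\label{prop:growth}
With $F_0:=\max_{0\le w\le1/2}F(0,w)$, one has
\begin{align}
F^\circ(s_*)&\le F_0+5\big(\Theta(s_*)-\Theta(0)\big),\label{eq:five}\\
F^\circ(s_*)&\le F_0+2\big(\Theta(s_*)-\Theta(0)\big)+1 .\label{eq:two}
\end{align}
\end{proposition}

\begin{proof}
Set $\Psi(s,w):=(1-3s-\min(w,0))_+$, so that $\Psi=1$ where $s=0$ in $\mathcal T$. The maxima of $F$ and $F+\Psi$ over the sections $s=\mathrm{const}$ of $\mathcal T$ are Lipschitz functions of $s$. It suffices to bound their derivatives almost everywhere by $5\Theta'$ and $2\Theta'$, respectively.

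Fix a Lebesgue point $s_0\in(0,s_*)$ of $\Theta'$ at which $\Theta$ is differentiable, a number $\ell>\Theta'(s_0)$, and any $P=(s_0,w_0)\in\mathcal T$. Say that a function $G$ has \emph{rate} $c$ if there are $h\downarrow0$ and $P_h=(s_0-h,w_h)\in\mathcal T$ with $G(P)-G(P_h)\le ch+o(h)$. We will prove:
\begin{enumerate}
\item[(a)] $F$ has rate $\ell+\min(4,4\ell)$;
\item[(b)] if $w_0<0$, then $F+\Psi$ has rate $2\ell$.
\end{enumerate}
If $w_0\ge0$, then $\Psi(P)-\Psi(P_h)\le-3h$, so (a) shows that $F+\Psi$ has rate $2\ell$ as well. The proposition follows by taking for $P$ a point where the maximum is attained.

By (H2) and (H4), we have $\alpha_t\ge1-\Theta'(s)$ almost everywhere in $\mathcal T$. The set of $s\in[s_0-h,s_0]$ with $\Theta'(s)\ge\ell$ has measure $o(h)$. When integrating a derivative of $F$ over this interval, we may thus assume that $\alpha_t>1-\ell$. Writing $\bar\alpha_i:=1-\alpha_i$, the derivative of $F$ in the direction $(1,m)$ is then at most
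\begin{equation}\label{eq:deriv}
\ell+(2+m)\bar\alpha_y+(3+m)\bar\alpha_u+(3+2m)\bar\alpha_\nu-(1+m)\alpha_\theta-m\alpha_\kappa .
\end{equation}
We always integrate along generic segments of slope $m$ in the interior of $\mathcal T$, with endpoints tending to $P$, and then use the continuity of $F$.

First take $m=-3/2$, which is parallel to the uncertainty line. Then \eqref{eq:deriv} equals
\[
\ell+2+\tfrac12(\alpha_\theta-\alpha_y)+\tfrac32(\alpha_\kappa-\alpha_u)\le\ell+4 .
\]
If $\ell<1$, then $\alpha_t>0$, and Proposition \ref{prop:slopes} gives $\alpha_u\ge\alpha_y\ge\alpha_\theta\ge\alpha_\kappa$. The bound then improves to $\ell+2$. This proves (a) for $\ell\ge1/2$.

For the remaining assertions, note that Proposition \ref{prop:slopes}, applied in turn to $(t,\theta,y)$, $(t,y,u)$ and $(y,\theta,\nu)$, yields
\begin{equation}\label{eq:full}
\alpha_t+\alpha_\theta>1\quad\Longrightarrow\quad\alpha_y=\alpha_u=\alpha_\nu=1 .
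\end{equation}
Neighborhoods of $P$ are henceforth intersected with the interior of $\mathcal T$.

\emph{Case 1: in every neighborhood of $P$, one has $\alpha_\kappa>0$ on a set of positive measure.} By (H3) this forces $w_0\ge0$, so only (a) with $\ell<1/2$ is at issue. Take $m=0$. By Lemma \ref{lem:tangent} (2), we can choose the segments so that $\alpha_\kappa>0$ almost everywhere on them. There $\alpha_\theta\ge\alpha_t>1/2$, by Proposition \ref{prop:slopes}. By \eqref{eq:full} and \eqref{eq:deriv}, $F$ has rate $\ell$.

In the other cases $\alpha_\kappa=0$ almost everywhere near $P$, and $\ell$ is arbitrary.

\emph{Case 2: in every neighborhood of $P$, one has $\alpha_\theta>\ell$ on a set of positive measure.} Take $m=-1$. By Lemma \ref{lem:tangent} (3), we can choose the segments so that $\alpha_\theta>\ell$ almost everywhere on them. Again \eqref{eq:full} applies and $F$ has rate $\ell$. So does $F+\Psi$, because $\Psi$ is non-increasing along these segments.

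\emph{Case 3: $\alpha_\theta\le\ell$ almost everywhere near $P$, and $P$ is not on the uncertainty line.} For $m=-3$, \eqref{eq:deriv} is at most $\ell+2\alpha_\theta\le3\ell$, which gives (a). For $m=-2$, it is at most $2\ell+\bar\alpha_u$. If $w_0<0$, then $\Psi=(1-a_u)_+$ near $P$. Its derivative is $-1$ where $a_u<1$, while $\bar\alpha_u=0$ where $a_u>1$, by (H3). This gives (b).

\emph{Case 4: $\alpha_\theta\le\ell$ almost everywhere near $P$, and $P$ is on the uncertainty line.} Now the segments of Case 3 leave $\mathcal T$, and we use (H5) instead. Let $b:=a^\circ(s_0)$ and let $h$ be small. For $0<h'<3h<h''<4h$,
\[
a(s_0-h'',w_0+h')\le b+h'e_\kappa,
\]
with equality in the $\kappa$ coordinate. By (H2), the derivative of $h'\mapsto H(b+h'e_\kappa)$ is bounded by generic values of $\alpha_\kappa$ near $P$. Hence $H(b+3he_\kappa)=H(b)$. Next, for $0<h'<h/2$ and $h<h''<2h$,
\[
a(s_0-h'',w_0+h'+h'')\le b+3he_\kappa+h'e_\theta,
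\]
with equality in the $\theta$ coordinate and strict inequality in the others. So (H2) and Lemma \ref{lem:tangent} (3) give $H(b+3he_\kappa+\frac h2e_\theta)\le H(b)+\ell h/2$. By (H1) and (H5), $F$ has rate $2\ell$ along the uncertainty line. This proves (a). It also proves (b), since $\Psi$ vanishes on the part of that line where $w<0$.
\end{proof}

\section{Local smoothing}\label{sec:LS}

We now prove the positive statements in Theorems \ref{thm:main} and \ref{thm:BR}, starting with waves for which $|U|\lesssim\sqrt L$.

\subsection{Away from the characteristic set}

\begin{proposition}\label{prop:unit}
Let $p\in\{5/2,4\}$, let $\lambda$ be large, and let $f=\Pi f$. Then
\[
\|e^{-it\sqrt L}f\|_{L^p([0,1]\times\He)}\lessapprox\lambda^{\sigma(p)}\|f\|_{p,\lambda}.
\]
\end{proposition}

\begin{proof}
Write $f=\sum_\gamma\Pi(\chi_\gamma^2f)$. The corresponding waves have bounded overlap, up to negligible errors. By Lemma \ref{lem:norm} and translation invariance, it is enough to show that
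\[
\|e^{-it\sqrt L}\Pi\tilde f\|_{L^p([0,1]\times\He)}\lessapprox\lambda^{\sigma(p)}\|\Pi\tilde f\|_{p,\lambda}+\lambda^{-10}\|\tilde f\|_2
\]
whenever $\operatorname{supp}\tilde f\subseteq\operatorname{supp}\chi$. Suppose that this fails by a factor $\lambda^\veps$ along a sequence $\lambda\to\infty$. After normalizing $\|\Pi\tilde f\|_2=1$ we have $\|\tilde f\|_2\le\lambda^{O(1)}$, so Section \ref{sec:chain} applies. Choose $s_*$ with $1-s_*<\veps$.

For $p=5/2$ one has $(q-1)F-q\Theta=\frac14(F-5\Theta)$ and $p\sigma(p)=0$. For $p=4$ one has $(q-1)F-q\Theta=F-2\Theta$ and $p\sigma(p)=1$. In either case, \eqref{eq:top}, \eqref{eq:bottom} and Proposition \ref{prop:growth} bound the left-hand side by $\lambda^{\sigma(p)+1-s_*+o(1)}\|\Pi\tilde f\|_{p,\lambda}$. This is a contradiction.
\end{proof}

\subsection{Near the characteristic set}

We use the planar local smoothing theorem \cite{GWZ,GLMX} in the following form. For $\varphi\in C_c^\infty((0,\infty)^2)$, $2\le p\le4$, $R\ge1$ and $\veps>0$,
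\begin{equation}\label{eq:GWZ}
\|e^{-it\sqrt{D_1D_2}}\varphi(D/R)V\|_{L^p([-1,1]\times\R^2)}\le C_\veps R^\veps\|V\|_{L^p(\R^2)} .
\end{equation}
This operator has cinematic curvature, since the Hessian of $\sqrt{\xi_1\xi_2}$ has rank one. By the Marcinkiewicz--Zygmund theorem, \eqref{eq:GWZ} holds for $\ell^2$-valued $V$. Multiplying by wide cutoffs, we may also take $V$ periodic in one variable, with the norms taken over a period.

\begin{proposition}\label{prop:dyadic}
Let $\beta_0\in C_c^\infty((1/2,2))$, $2\le p<\infty$ and $\veps>0$. Then, for all $R\ge1$,
\[
\|e^{-it\sqrt L}\beta_0(\sqrt L/R)f\|_{L^p([0,1]\times\He)}\le C_\veps R^{\sigma(p)+\veps}\|f\|_p .
\]
\end{proposition}

\begin{proof}
The case $p=2$ is trivial, and for $p=\infty$ the estimate is that of \cite{MS99}. By interpolation we may assume that $p\in\{5/2,4\}$. Since $|U|\le L$, a Littlewood--Paley decomposition in $U$ produces $O(\log2R)$ pieces. The piece with $|U|\le2R$ is covered by Proposition \ref{prop:unit} and Lemma \ref{lem:norm}.

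By symmetry it remains to consider $KR/2\le U\le2KR$, where $2\le K\lesssim R$. After a dilation, both $\sqrt L$ and $U$ lie in $[\lambda/2,2\lambda]$ on the spectrum of $f$, with $\lambda:=R/K$, and we have to show that
\[
\frac1K\int_0^K\|e^{-it\sqrt L}f\|_p^p\ud t\lesssim R^\veps\lambda^{p\sigma(p)}\|f\|_p^p .
\]
Suppose first that $\lambda$ is large. By Proposition \ref{prop:unit}, applied on each interval $[T,T+1]$, and by Lemma \ref{lem:norm}, it suffices to prove that
\begin{equation}\label{eq:long}
\frac1K\int_{-K}^K\|e^{-iT\sqrt L}f\|_{p,\lambda}^p\ud T\lesssim R^\veps\|f\|_{p,\lambda}^p .
\end{equation}
The spectrum of $A:=L/U$ consists of odd integers. For $G\in\mathcal G_\omega$ we can therefore define
\[
V_Gf(\vartheta,v):=\big(\langle e^{i(\vartheta A+vU)}f,\phi\rangle\big)_{\phi\in G},\qquad(\vartheta,v)\in(\R/2\pi\Z)\times\R .
\]
On the spectrum of $f$, the operators $e^{i(\vartheta A+vU)}$ with bounded $\vartheta,v$ are of the type in Lemma \ref{lem:norm}, uniformly in $\vartheta$ and $v$. Average over $\vartheta\in[0,2\pi]$ and $v\in[0,1]$, and recall that $\mathcal G_\omega$ is invariant under the central translation $e^{iU}$. We find that $\|f\|_{p,\lambda}^p$ agrees, up to factors $\lessapprox1$, with
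\[
\sum_\omega\omega^{4-2p}\sum_{G\in\mathcal G_\omega/\Z}\|V_Gf\|^p_{L^p(\ell^2)} .
\]
The same holds for $e^{-iT\sqrt L}f$, uniformly in $T$. Since $L=AU$,
\[
V_Ge^{-iT\sqrt L}f=e^{-iT\sqrt{D_\vartheta D_v}}V_Gf,
\]
and both frequencies of $V_Gf$ are comparable to $\lambda$. Now \eqref{eq:long} follows from \eqref{eq:GWZ}, rescaled by $K$.

If $\lambda$ is bounded, then the same argument works with $\|\cdot\|_p$ in place of $\|\cdot\|_{p,\lambda}$, and with the functions $(\vartheta,v)\mapsto e^{i\vartheta A}f(z,v)$, $z\in\mathbb C$, in place of $V_Gf$. Indeed, on the spectrum of $f$ the operators $e^{i\vartheta A}$ and $e^{-it\sqrt L}$, $|t|\le1$, then have uniformly integrable kernels.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:main} and \ref{thm:BR}]
By complex conjugation, Proposition \ref{prop:dyadic} also holds for $e^{it\sqrt L}$. Summing over dyadic $R$ gives the estimate in Theorem \ref{thm:main}. The low frequencies are harmless, because $\cos(t\sqrt L)$ and $\sin(t\sqrt L)/\sqrt L$ are smooth functions of $L$.

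Up to a smooth compactly supported function of $L$, we have
\[
(1-L)_+^\delta=\int_\R k(t)\,e^{-it\sqrt L}\beta_0(\sqrt L)\ud t,\qquad|k(t)|\lesssim(1+|t|)^{-1-\delta}.
\]
By dilation, H\"older's inequality and Proposition \ref{prop:dyadic}, the part where $1+|t|\eqsim R$ has norm $O(R^{\sigma(p)+\veps-\delta})$ on $L^p$. These bounds are summable for $\delta>\sigma(p)$, and duality takes care of $L^{p'}$.
\end{proof}

\section{Sharpness of the results}\label{sec:sharp}

The negative statements in both theorems come from one family of operators. Let $\psi\in C_c^\infty((1/4,3/4))$ be non-negative with $\psi(1/2)>0$, let $\beta_0(1)=1$, and set
\[
T_\lambda:=\int\psi(t)\,e^{it(\lambda-\sqrt L)}\beta_0(\sqrt L/\lambda)\ud t .
\]
The estimate in Theorem \ref{thm:main}, with $f_1=-i\sqrt Lf_0$, would give $\|T_\lambda\|_{p\to p}\lesssim\lambda^\sigma$. Also, $T_\lambda=m(L/\lambda^2)$ with $\operatorname{supp}m\subseteq[1/4,4]$ and $\|m^{(j)}\|_1\lesssim\lambda^{j-1}$. The formula $m(\tau)=c_\delta\int_0^4m^{(\delta+1)}(\tau')(\tau'-\tau)_+^\delta\ud\tau'$, with the Weyl derivative, shows that boundedness of $(1-L)_+^\delta$ on $L^p$ would give $\|T_\lambda\|_{p\to p}\lesssim\lambda^\delta$. The following result thus completes both proofs.

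\begin{theorem}\label{thm:sharp}
For $2\le p<\infty$ and large $\lambda$, one has $\|T_\lambda\|_{p\to p}\gtrsim\lambda^{\sigma(p)}$.
\end{theorem}

\begin{proof}
Since $T_\lambda$ is its own transpose, $\|T_\lambda\|_{p\to p}\ge\|T_\lambda\|_{2\to2}\gtrsim1$. For the other two bounds we may replace $T_\lambda$ by $T_\lambda\zeta(8U/\lambda)$, which restricts us to $|\kappa|\le2$. The rays from the identity with $t>0$ and $|\kappa t|<2\pi$ parametrize the complement of the center diffeomorphically, with $t$ equal to the Carnot--Carath\'eodory distance $d$ from the identity (see \cite{Ju}). So the wave kernel is conormal to $\{t=d(g)\}$. By stationary phase, near $g_0:=(1/2,0)$ the convolution kernel of our operator is
\[
\lambda e^{i\lambda d(g)}\big(b(g)+O(\lambda^{-1})\big),\qquad b\text{ smooth},\quad b(g_0)\ne0 .
\]

Let $\lambda^{-1/3}\le\omega\le1$. The function $Yd$ is the sine of the angle $\theta$ with which the ray arrives. It vanishes at $g_0$, with nonzero differential. Hence the set $\Omega$ of those $g'$ in a small neighborhood of $g_0$ for which $|Yd(g')|\le\omega$ has measure comparable to $\omega$. For $g'\in\Omega$, put $\Phi(g):=d(g'g)$, and for a small $c>0$ consider
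\[
Q:=\{|x|\le c\lambda^{-1}\omega^{-2},\ |y|\le c\lambda^{-1}\omega^{-1},\ |u|\le c\lambda^{-1}\}.
\]
This box has diameter $O(\omega)$, so $Y\Phi=O(\omega)$ on it. The eikonal equation $(X\Phi)^2+(Y\Phi)^2=1$ gives $X\Phi=1+O(\omega^2)$, and $\partial_u\Phi=O(1)$. Integrating along $X$, $Y$ and $\partial_u$ in turn, we obtain $\Phi(g)=d(g')+x+O(c/\lambda)$ on $Q$.

Define $f(g'^{-1}):=e^{-i\lambda d(g')}\mathbf 1_\Omega(g')$. Its image has size $\gtrsim\lambda\omega$ on $Q$, and $|Q|\eqsim(\lambda\omega)^{-3}$. Therefore
\[
\|T_\lambda\|_{p\to p}\gtrsim\lambda^{1-3/p}\omega^{1-4/p}.
\]
The choices $\omega=1$ and $\omega=\lambda^{-1/3}$ give the exponents $1-\frac3p$ and $\frac23-\frac5{3p}$.
\end{proof}

\appendix

\section{Incidences in the plane}\label{sec:app}

This appendix adapts the classical arguments of Kaufman \cite{Ka} and Falconer \cite{Fa} to the form needed in Proposition \ref{prop:slopes}; compare \cite{CPZ}.

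We regard $(A,B,C)\in\R^3$ as the point $(A,C)$ together with the line of slope $B$ through it. For $\delta\in(0,1)$ and $d\in[0,1]^3$ with $d_3\le d_1+d_2$, a \emph{$d$-box} is a set of the form
\[
\{(A',B',C'):|A'-A|\le\delta^{d_1},\ |B'-B|\le\delta^{d_2},\ |C'-C-B(A'-A)|\le\delta^{d_3}\}.
\]

\begin{lemma}\label{lem:planar}
Let $\alpha\in[0,1]^3$. Suppose that for each $\veps>0$ there are arbitrarily small $\delta$ and random points $(A,B,C)$ in a fixed bounded set with the following property. For all $d$, each $d$-box has probability at most $\delta^{\alpha\cdot d-\veps}$, and the range of the random point is covered by $\delta^{-\alpha\cdot d-\veps}$ such boxes. Then $\alpha_1>0$ implies $\alpha_3\ge\alpha_2$, $\alpha_2>0$ implies $\alpha_3\ge\alpha_1$, and $\alpha_1+\alpha_2>1$ implies $\alpha_3=1$.
\end{lemma}

\begin{proof}
Let $D:=C-AB$, and let $\mathsf p$ and $\mathsf l$ be the squares of the $\delta$-grid containing $(A,C)$ and $(B,D)$. Then $\mathsf p$, $\mathsf l$ and $(\mathsf p,\mathsf l)$ correspond to $d=(1,0,1)$, $(0,1,1)$ and $(1,1,1)$. Call $\mathsf p$ and $\mathsf l$ \emph{heavy} if their probabilities are at least $\delta^{\alpha_1+\alpha_3+2\veps}$ and $\delta^{\alpha_2+\alpha_3+2\veps}$, respectively. Both are heavy with probability $1-O(\delta^\veps)$.

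Suppose that $\alpha_1>0$, and set $\eta:=4\veps/\alpha_1$. Take a second sample $(A',B',C')$ with the same $\mathsf l$, conditionally independent of the first. If $\mathsf l$ is heavy, then the bound for $d=(\eta,1,1)$ shows that $|A-A'|\le\delta^\eta$ has conditional probability $O(\delta^\veps)$. Otherwise $\mathsf p$ and $\mathsf p'$ leave $O(\delta^{-\eta})$ choices for $\mathsf l$. A triple $(\mathsf p,\mathsf l,\mathsf p')$ with $\mathsf l$ heavy has probability $O(\delta^{2\alpha_1+\alpha_2+\alpha_3-4\veps})$. Counting triples, we find
\[
1\lesssim\delta^{-2(\alpha_1+\alpha_3+\veps)-\eta}\,\delta^{2\alpha_1+\alpha_2+\alpha_3-4\veps},
\]
so $\alpha_3\ge\alpha_2$. The second assertion follows from the symmetry $(A,B,C)\mapsto(B,A,AB-C)$.

For the third, let $\mu$ and $\mu'$ be the laws of $(A,C)$ and $(B,D)$. Let $\mathcal I$ be the $\mu\times\mu'$-measure of the set where $|C-D-AB|\lesssim\delta$. At least $\delta^{-\alpha_1-\alpha_2-\alpha_3+O(\veps)}$ heavy pairs $(\mathsf p,\mathsf l)$ occur, whence $\mathcal I\ge\delta^{\alpha_3+O(\veps)}$.

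On the other hand, $\mathcal I\lesssim\delta\int\mathcal R(\mu*\varphi_\delta)\ud\mu'$. Here $\varphi_\delta$ is a non-negative compactly supported mollifier at scale $\delta$, and $\mathcal Rf(B,D):=\int f(A,D+AB)\ud A$. This Radon transform gains half a derivative on local $L^2$ Sobolev spaces. Write $\mu*\varphi_\delta$ as a uniformly smooth function plus the sum of $\mu_r:=\mu*(\varphi_r-\varphi_{2r})$ over $r=\delta,2\delta,4\delta,\dots\le1$. Let $m(r)$ and $m'(r)$ be the largest masses that $\mu$ and $\mu'$ give to a square of side $r$. Then $\|\mu_r\|_{H^k}\lesssim r^{-k-1}m(r)^{1/2}$ for $k\ge-1$. By the Sobolev inequality on squares of side $r$,
\[
\int|\mathcal R\mu_r|\ud\mu'\lesssim\frac{m'(r)^{1/2}}r\big(\|\mu_r\|_{H^{-1/2}}+r^2\|\mu_r\|_{H^{3/2}}\big)\lesssim r^{-3/2}\big(m(r)m'(r)\big)^{1/2}.
\]
By assumption, $m(r)\lesssim\delta^{-\veps}r^{\alpha_1+\alpha_3}$ and $m'(r)\lesssim\delta^{-\veps}r^{\alpha_2+\alpha_3}$. Summing over $r$, we obtain
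\[
\delta^{\alpha_3+O(\veps)}\lesssim\delta+\delta^{\alpha_3+(\alpha_1+\alpha_2-1)/2}.
\]
If $\alpha_1+\alpha_2>1$, this forces $\alpha_3=1$.
\end{proof}

\end{document}
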